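\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\qq}{\mathfrak{q}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Sg}{\mathcal{S}_g}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ew}{\operatorname{ew}}
\newcommand{\sys}{\operatorname{sys}}

\title{Random quadrangulations of large edge-width\\ are two-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A uniform bipartite quadrangulation of genus $g\geq1$ with $n$ faces
converges, at scale $n^{1/4}$, to the Brownian surface, a fractal of
dimension~$4$. We condition it to have no non-contractible cycle
shorter than $\ell$, and show that the dimension drops from $4$ to $2$
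exactly when $\ell/n^{1/4}\to\infty$. In that regime the distances are
of order $\ell$, and every subsequential scaling limit is a rectifiable
surface of genus $g$ and finite area, with a shortest non-contractible
loop through each of its points.

We also show that the proportion of rooted maps of genus $g$ with $n$
edges whose face-width is at least $\ell$ is $\exp(-\Theta(\ell^4/n))$,
for $\ell$ ranging from the typical order $n^{1/4}$ to the extremal
order $n^{1/2}$. The proofs rely on the encoding of quadrangulations by
labelled $g$-trees.
\end{abstract}

\section{Introduction}

This article deals with the geometry of large uniform maps on the closed
oriented surface $\Sg$ of genus $g\geq1$ under a connectivity
constraint. Let $\Q_n$ be the set of rooted bipartite quadrangulations
of $\Sg$ with $n$ faces, which is in bijection with the set of rooted
maps of genus $g$ with $n$ edges. Bender and Canfield \cite{BC} proved
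that
\begin{equation}\label{eq:count}
|\Q_n|\sim c_g\, n^{\frac52(g-1)}\,12^n .
\end{equation}
Chapuy, Marcus and Schaeffer \cite{CMS} derived this formula from a
bijection with labelled one-face maps. They predicted a continuum limit
at scale $n^{1/4}$, and conjectured that it is insensitive to simple
constraints on degrees or connectivity. The limit, now called the
\emph{Brownian surface}, was constructed by Bettinelli and Miermont
\cite{BM}, after the planar case had been settled by Le Gall \cite{LG}
and Miermont \cite{Mi13}. It is homeomorphic to $\Sg$ and has Hausdorff
dimension $4$ \cite{Be10,Be12}.

The basic measure of connectivity that is specific to positive genus is
the \emph{face-width}, or representativity, of a map \cite{MT}. It is
half the \emph{edge-width} of the associated quadrangulation, that is,
half the length of its shortest non-contractible cycle. Bender, Gao and
Richmond \cite{BGR} showed that it is typically at least of order
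$\log n$, and it follows from \cite{Be12} that its typical order is
$n^{1/4}$. Its largest possible order is $n^{1/2}$, by the systolic
inequalities of Gromov and Hutchinson \cite{Gr,Hu,CHM}. To our knowledge,
neither the number nor the shape of the maps between these two scales
has been determined.

Our purpose is to describe this whole range. Let $\Q_{n,\ell}$ be the
set of elements of $\Q_n$ of edge-width at least $\ell$. We prove
(Theorem~\ref{thm:count}) that
\begin{equation}\label{eq:main}
|\Q_{n,\ell}|= n^{\frac52(g-1)}\,12^n\,e^{-\Theta(\ell^4/n)}
\qquad\text{for } n^{1/4}\ll\ell\leq c\sqrt n .
\end{equation}
Our main result (Theorem~\ref{thm:main}) is that \emph{whenever
$\ell/n^{1/4}\to\infty$, a uniform element of $\Q_{n,\ell}$ with its
distances divided by $\ell$ is tight for the Gromov--Hausdorff topology,
and every limit is a rectifiable surface of genus $g$ with positive and
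finite two-dimensional Hausdorff measure}. The threshold is sharp: for
$\ell=O(n^{1/4})$ the limits have dimension $4$
(Corollary~\ref{cor:brown}). Thus a constraint on the face-width leaves
the universality class of \cite{CMS} exactly beyond the scale $n^{1/4}$.
We do not prove that the two-dimensional limit is unique.

In two-dimensional Euclidean quantum gravity \cite{ADJ}, uniform maps
stand for a sum over all metrics, and this sum is dominated by fractals.
Our result shows that a single topological constraint, with no condition
on degrees and no prescribed foliation, restores a classical geometry.
The picture behind the proofs is that the conditioned map consists of
about $\ell^4/n$ cells of diameter $\sqrt n/\ell$, each of which has a
bounded cost and the volume of a Brownian ball. The main step
(Theorem~\ref{thm:slack}) is to show that every vertex lies on a
non-contractible closed walk of length $\ell+O(n^{1/4})$. This is a
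probabilistic counterpart of a familiar property of extremal metrics in
systolic geometry \cite{Gr,Ca}, and it rules out bottlenecks. The
exponent in \eqref{eq:main} is an area, as in the upper large
deviations of planar first passage percolation \cite{BGS}.

\section{Maps, labels and trees}

The genus $g\geq1$ is fixed. The letters $c$ and $C$ denote positive
constants that depend only on $g$ and may change from line to line.

\subsection{Edge-width and packing numbers}

We write $d$ for the graph distance in a quadrangulation $\qq\in\Q_n$.
Such a map has $n+2-2g\leq n$ vertices. For a vertex $x$, let $\sys(x)$
be the length of a shortest non-contractible closed walk through $x$.
This is an even number, and the edge-width is
$\ew(\qq)=\min_x\sys(x)$. The \emph{packing number} $P_r(X)$ of a
metric space $X$ is the largest number of points of $X$ at mutual
distances greater than $r$. We write $P_r(\qq)$ for that of the vertex
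set of $\qq$.

\subsection{The closure of a labelled map}\label{sec:closure}

A map is \emph{labelled} if its vertices carry integers $\lambda(v)$
that differ by at most $1$ along each edge. Its \emph{closure} is built
as follows. Put in each face a new vertex, the \emph{source} of the
face, whose label is one less than the minimum label of the face. Join
each corner by a \emph{chord} to its \emph{successor}: this is the next
corner along the contour of the face whose label is smaller by one, or
the source if there is no such corner. Then erase the original edges.
We use two elementary facts.
\begin{itemize}
\item[(F1)] The corners over which a chord passes have labels at least
equal to that of its initial corner.
\item[(F2)] If the labels in an interval of the contour have range at
most $r$, then the vertices of this interval are at mutual distances at
most $2r+2$ in the closure.
\end{itemize}

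A \emph{$g$-tree} is a map of genus $g$ with one face. By
\cite[Theorem~1 and Corollary~2]{CMS}, the closure is a bijection
between labelled $g$-trees with $n$ edges, up to translation of the
labels, and bipartite quadrangulations with $n$ faces and a marked
vertex $x$. The marked vertex is the source, and if it gets the label
$0$ then $\lambda=d(x,\cdot)$. Each rooted labelled $g$-tree
corresponds to two rooted pointed quadrangulations.

We also need Miermont's extension to several faces \cite{Mi09}. The
closure of any labelled map of genus $g$ with $n$ edges is a bipartite
quadrangulation $\qq$ of genus $g$ with $n$ faces. The labelled map can
be recovered from $\qq$ and $\lambda$, and
\begin{equation}\label{eq:delays}
\lambda(v)=\min\{\lambda(x)+d(x,v)\,:\, x\text{ is a source}\}.
\end{equation}

\subsection{Two estimates on labelled trees}

A \emph{labelled forest} is a sequence of rooted labelled plane trees
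whose roots have label $0$. The number of those with $p$ trees and $k$
edges is
\begin{equation}\label{eq:forest}
3^k\,\frac{p}{2k+p}\binom{2k+p}{k}.
\end{equation}
For a labelled plane tree $T$, let $O_r(T)$ be the largest number of
intervals of its contour, with disjoint interiors, whose two ends have
labels differing by at least $r$. The next two lemmas are proved in the
appendix.

\begin{lemma}\label{lem:forest}
For all $p,k\geq1$ and $r>0$, a uniform labelled forest with $p$ trees
and $k$ edges satisfies
$\PP(\max|\lambda|\geq r)\leq C\exp(-c\,(r^4/k)^{1/3})$.
\end{lemma}

\begin{lemma}\label{lem:osc}
For all $r\geq1$ and $m\geq0$, a uniform labelled plane tree $T$ with
$n$ edges satisfies $\PP(O_r(T)\geq m)\leq C\exp(Cn/r^4-cm)$.
\end{lemma}

\section{The core of a $g$-tree and the resampling of forests}

\subsection{The core and the shortest loops}

Let $(\qq,x)$ be a pointed quadrangulation and $\ttt$ its $g$-tree,
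labelled by $d(x,\cdot)$. The \emph{core} of $\ttt$ is what remains
after deleting leaves as long as possible. Let $\kappa(x)$ be the
minimum label on the core. The following lemma was observed by Guitter
\cite{Gu} on the torus.

\begin{lemma}\label{lem:core}
Every non-contractible closed walk of $\qq$ visits a vertex of the
core, and $\sys(x)=2\kappa(x)$.
\end{lemma}
\begin{proof}
The complement of the core in $\Sg$ is an open disc, and chords meet
the core only at vertices. This gives the first claim, and hence
$\sys(x)\geq2\kappa(x)$.

Let $v$ be a vertex of the core with label $\kappa(x)$. Choose two
corners of $v$ that lie in different corners of the core, and follow
successors from each of them until the two paths meet. We obtain a
simple cycle that meets the core only at $v$ and has edges of the core
on both sides. Suppose it bounds a disc. The part of the core in this
disc has no leaf except possibly $v$, so it contains a cycle. That cycle
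separates $\Sg$, which is impossible in a map with one face. Hence our
cycle is not contractible, and joining it to $x$ by a descending path
gives a non-contractible closed walk of length $2\kappa(x)$.
\end{proof}

Let $\rho$ be an integer with $1\leq\rho<\kappa(x)$. A vertex is
\emph{outer} if it can be joined to the core by a path of $\ttt$ whose
labels all exceed $\rho$. The other vertices of $\qq$, including $x$,
are \emph{inner}. The inner vertices of $\ttt$ form a non-empty family
of plane trees, the \emph{forest at level $\rho$}. Each of these trees
has a \emph{root} of label $\rho$, attached to an outer vertex of label
$\rho+1$. We denote by $\Delta(x,\rho)$ the number of edges of the
forest.

\begin{lemma}\label{lem:hull}
The chords with an outer end are those issued from outer corners. They
end at outer vertices or at roots, and they do not depend on the shapes
and labels of the trees of the forest. Two roots that are consecutive
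along the contour have a common neighbour in $\qq$ with label $\rho+1$.
\end{lemma}
\begin{proof}
The contour enters and leaves a tree of the forest through its root. So
an inner corner of label greater than $\rho$ has its successor in the
same tree. An inner corner of label at most $\rho$ has a successor of
label less than $\rho$, which is inner. The contour visits an outer
corner of label $\rho+1$ just before entering a tree. So an outer corner
of label at least $\rho+2$ finds its successor before the next tree,
and the successor of an outer corner of label $\rho+1$ is the first
corner of the next root. Finally, the vertex to which a root is
attached has one corner just before the tree and one just after it.
Their successors are this root and the next one.
\end{proof}

\subsection{Balls centred on short loops}

The next lemma is a discrete form of Gromov's lower bound for the area
of balls \cite[Section~5]{Gr}.

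\begin{lemma}\label{lem:thick}
Suppose that $\ew(\qq)\geq\ell$, that $\sys(x)\leq\ell+R$, and that
$1\leq r\leq R\leq\ell/4$. Then there are at least $c(R/r)^2$ vertices
within distance $R$ of $x$ whose mutual distances exceed $r$.
\end{lemma}
\begin{proof}
We may assume $R\geq100r$. Put $\kappa=\kappa(x)$ and let
$\gamma(0),\ldots,\gamma(2\kappa)$ be a shortest non-contractible
closed walk from $x$. By Lemma~\ref{lem:core}, $\gamma(\kappa)$ is on
the core and both halves of $\gamma$ are geodesics.

Let $t$ be an integer in $[3R/4,R-1]$, and put $u=\gamma(t)$ and
$v=\gamma(2\kappa-t)$. A geodesic from $u$ to $v$ and the arc of
$\gamma$ from $v$ to $u$ through $x$ form a closed walk of length at
most $4t<\ell$, which is contractible. Replacing the arc by the geodesic
therefore gives a non-contractible closed walk. Hence
$2\kappa-2t+d(u,v)\geq\ell$, and $d(u,v)\geq 2t-R\geq R/2$.

Apply Lemma~\ref{lem:hull} at level $t$. Descending along $\gamma$ from
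the core, we meet only outer vertices until we reach the label $t$. So
$u$ and $v$ are roots, and they are joined by a path with labels in
$\{t,t+1\}$. This path has vertices at every distance from $u$ up to
$R/2$, so it has at least $cR/r$ vertices at mutual distances greater
than $r$. It remains to use $cR/r$ values of $t$ that are more than
$r+1$ apart.
\end{proof}

Take $x$ on a shortest non-contractible cycle and apply the lemma with
$\ew(\qq)$ in place of $\ell$. We find that every $\qq\in\Q_{n,\ell}$
satisfies
\begin{equation}\label{eq:packlow}
P_r(\qq)\geq c\,(\ell/r)^2\qquad\text{for }1\leq r\leq\ell/4 .
\end{equation}
In particular $\Q_{n,\ell}$ is empty unless $\ell\leq C\sqrt n$.

\subsection{Every vertex lies on a short loop}

\begin{theorem}\label{thm:slack}
For all $n$ and $\ell\geq2$ such that $\Q_{n,\ell}$ is not empty, and
all $y\geq1$, a uniform element of $\Q_{n,\ell}$ satisfies
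\[
\PP\Big(\max_x\,\sys(x)\geq\ell+y\,n^{1/4}\Big)\leq C\exp(-c\,y^{4/3}).
\]
\end{theorem}
\begin{proof}
We may assume that $\ell$ is even. For $\qq\in\Q_{n,\ell}$ put
$H(x)=\kappa(x)-\ell/2\geq0$. Call a triple $(\qq,x,\rho)$ \emph{free}
if $\qq\in\Q_{n,\ell}$ and $1\leq\rho\leq H(x)$. By
Lemmas~\ref{lem:core} and~\ref{lem:hull}, a non-contractible closed
walk through an inner vertex visits both a root and the core. So
\begin{equation}\label{eq:inner}
\sys(z)\geq2(\kappa(x)-\rho)\qquad\text{for every inner vertex }z .
\end{equation}

\emph{Resampling.} In a free triple, replace the forest at level $\rho$
by any labelled forest with the same numbers of trees and edges, keeping
the labels of the roots. Then translate all labels so that their minimum
is $1$. We obtain a triple $(\qq',x',\rho')$, where $\rho'$ is the new
label of the roots. It has the same outer vertices, and
$\kappa(x')-\rho'=\kappa(x)-\rho\geq\ell/2$.

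We claim that this triple is free. A non-contractible closed walk of
$\qq'$ through an inner vertex has length at least $\ell$ by
\eqref{eq:inner}. A closed walk that visits only outer vertices is also
a closed walk of $\qq$, by Lemma~\ref{lem:hull}. It has the same
homotopy class in both maps, because its chords join the same corners
across the disc complementary to the outer part of $\ttt$. Hence
$\ew(\qq')\geq\ell$, which proves the claim.

We may count rooted $g$-trees by rooting them on the core, with a weight
inversely proportional to the number of edges of the core. Resampling
preserves this weight. The free triples are thus partitioned into
classes, in each of which $\Delta$ is constant and the forest is
uniform. In a class, $\rho-1$ is the depth of the minimum label of the
forest below the label of its roots.

Let $M\geq1$ and let $r\geq1$ be an integer. By Lemma~\ref{lem:forest},
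in a class with $\Delta\leq M$ at least half of the triples have
$\rho\leq CM^{1/4}$, and a proportion at most
$C\exp(-c(r^4/M)^{1/3})$ have $\rho>r$. A given $\qq$ has at most
$CnM^{1/4}$ pairs $(x,\rho)$ with $\rho\leq CM^{1/4}$. Therefore the
number
\[
N(r,M)=\#\{(x,\rho)\,:\,r<\rho\leq H(x),\ \Delta(x,\rho)\leq M\}
\]
satisfies, for $\qq$ uniform in $\Q_{n,\ell}$,
\begin{equation}\label{eq:N}
\EE\,N(r,M)\leq Cn\,M^{1/4}\exp\big(-c\,(r^4/M)^{1/3}\big).
\end{equation}

\emph{Iteration.} We conclude by an iteration in the manner of De
Giorgi. Let $\mu(t)$ be the number of vertices $z$ with $H(z)\geq t$.
Suppose that $t\geq0$ and $H(x)\geq t+\rho$. By \eqref{eq:inner}, all
inner vertices at level $\rho$ have $H\geq t$, so that
$\Delta(x,\rho)\leq\mu(t)$. Letting $\rho$ vary in $(r,2r]$, we obtain
\begin{equation}\label{eq:step}
\mu(t)\leq M\quad\Longrightarrow\quad r\,\mu(t+2r)\leq N(r,M).
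\end{equation}
Put $M_j=n2^{-j}$ and $r_j=\lceil y(j+1)M_j^{1/4}\rceil$ for
$0\leq j\leq J=\lfloor\log_2n\rfloor$. By \eqref{eq:N} and Markov's
inequality, the probability that $N(r_j,M_j)>r_jM_j/2$ for some $j$ is
at most
\[
\sum_{j\geq0}C\,2^j\exp\big(-c\,(y(j+1))^{4/3}\big)\leq C\exp(-c\,y^{4/3}).
\]
Outside this event, start from $\mu(0)\leq M_0$ and apply
\eqref{eq:step} repeatedly. We get
$\mu(2r_0+\cdots+2r_J)\leq M_J/2<1$. Since
$r_0+\cdots+r_J\leq Cyn^{1/4}$, this means that
$\max_xH(x)\leq Cyn^{1/4}$. The theorem follows by rescaling $y$.
\end{proof}

\section{The enumeration of quadrangulations by edge-width}

\subsection{Packing numbers of uniform quadrangulations}

\begin{lemma}\label{lem:pack}
For all $r\geq1$ and $m\geq0$, a uniform element $\qq$ of $\Q_n$
satisfies
\[
\PP(P_r(\qq)\geq m)\leq C\exp(Cn/r^4-cm).
\]
\end{lemma}
\begin{proof}
We first reduce to plane trees, using \cite[Theorem~5]{CFF}. It gives a
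bijection between $2^{n+1}$ copies of the set of rooted $g$-trees with
$n$ edges, and the set of rooted plane trees with $n$ edges equipped
with a permutation of their vertices into $n+1-2g$ signed cycles of odd
length. The graph of the $g$-tree is obtained by merging the vertices
of each cycle.

For a labelled plane tree $T$, let $w_g(T)$ be the number of such
permutations, without signs, that preserve the labels. The labelled
graph of a uniform labelled $g$-tree is then obtained, by $2g$
identifications of vertices with equal labels, from a uniform labelled
plane tree biased by $w_g$. Moreover $\sum_Tw_g(T)$ is $4^g$ times the
number of rooted labelled $g$-trees. So \eqref{eq:count} shows that
$\EE w_g$ is of order $n^{5g/2}$ for $T$ uniform.

Let $n_i$ be the number of vertices of $T$ with label $i$, and let
$S=\sum_in_i^3$ (compare \cite{Ch}). Since
$\sum_in_i^{2j+1}\leq S^j$ for $j\geq1$, we have $w_g\leq CS^g$. If
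$S\geq Cn$, we can choose $2g$ disjoint $3$-cycles one after the other,
each in at least $cS$ ways, and so $w_{2g}\geq cS^{2g}$. Using
\eqref{eq:count} in genus $2g$, we get
\[
\EE w_g^2\leq C(\EE w_{2g}+n^{2g})\leq Cn^{5g}\leq C(\EE w_g)^2 .
\]
By the Cauchy--Schwarz inequality, Lemma~\ref{lem:osc} thus also holds
for the biased tree, with other constants.

Now let $\rho\geq1$ be an integer and $O=O_\rho(T)$. The contour of $T$
splits greedily into at most $O+1$ intervals, on each of which the
labels have range at most $2\rho$. Each interval visits a subtree.
Delete the edge that joins the top vertex of this subtree to its parent,
unless the top vertex is the root. At most $O$ edges are deleted. Any
interval that visits a vertex $v$ also visits the top of the component
of $v$, so the labels of each component have range at most $4\rho$.

After the $2g$ identifications, the components have label range at most
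$4\rho(2g+1)$. The deleted edges cut the contour of the $g$-tree into at
most $2O+1$ intervals, each within one component. By (F2), and counting
the source separately, we get $P_r(\qq)\leq2O+2$ for
$r\geq(16g+10)\rho$. This proves the lemma for $r\geq16g+10$. For
smaller $r$ it follows from $P_r(\qq)\leq n$.
\end{proof}

\subsection{Barriers and links}

We now construct many quadrangulations of large edge-width. Let $\xi$ be
a large integer and $\varepsilon\in(0,1/2]$. Consider a rooted labelled
plane tree with root label $0$, and its corners $c_0,\ldots,c_{2k}$ in
contour order. A corner is an \emph{entrance} if its label is smaller
than all earlier labels. It is an \emph{exit} if no later label is
smaller. Every corner other than an exit has a successor later in the
list, and we call the corresponding chord \emph{internal}.

The tree is a \emph{barrier} if its minimum label is at most $-10\xi$,
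and if no path of at most $\varepsilon\xi$ internal chords, with labels
in $[-8\xi,-2\xi]$, joins the vertex of an entrance to the vertex of an
exit. Paths of length zero are included.

\begin{lemma}\label{lem:barrier}
There are constants $A\geq1$ and $\varepsilon>0$ such that, for $\xi$
large and $A\xi^4\leq k\leq2A\xi^4$, at least half of the labelled
plane trees with $k$ edges are barriers.
\end{lemma}
\begin{proof}
The minimum label divided by $k^{1/4}$ converges in law to an almost
surely negative variable \cite{CS}. So we can fix $A$ such that the
minimum is at most $-10\xi$ with probability at least $3/4$.

Suppose that this holds and that a forbidden path exists. Consider the
closure of the tree, which is a uniform pointed planar quadrangulation.
There, the chord from the exit ends at an entrance, and successive
entrances are joined by internal chords. So the path extends to a closed
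walk of length at most $2\varepsilon\xi+2$, with labels in
$[-8\xi-1,-2\xi]$, that uses exactly one non-internal chord. We extract
from it a simple cycle containing this chord. An arc drawn in the face
of the tree from the root corner to the source crosses this chord once
and crosses no internal chord. The cycle therefore separates the root
vertex from the source. A geodesic between these two vertices has its
first $\xi$ steps on one side and its last $\xi$ steps on the other.
Both sides thus have diameter at least $(2A)^{-1/4}k^{1/4}$.

Le Gall and Paulin \cite[Corollary~1.2]{LGP} proved that, for each
$\delta>0$, with probability tending to $1$ a uniform planar
quadrangulation with $k$ faces has no simple cycle of length
$o(k^{1/4})$ whose two sides both have diameter at least
$\delta k^{1/4}$. Hence our event has probability at most $1/4$ if
$\varepsilon$ is small enough and $\xi$ is large.
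\end{proof}

Fix these constants $A$ and $\varepsilon$. By Lemma~\ref{lem:forest} we
can also fix $K$ such that, for every labelled forest size
$k\leq80A\xi^4$, the probability that $\max|\lambda|>K\xi$ is at most
$1/4$.

A \emph{link} is a labelled path of some length $\sigma$, called the
\emph{spine}, with a labelled plane tree grafted at the beginning of
each of the $2\sigma$ sides of its edges. We require the following.
\begin{itemize}
\item We have $\xi^2\leq\sigma\leq2\xi^2$. The labels of the spine lie
in $[0,6\xi]$, and those of its middle third lie in $[5\xi,6\xi]$.
\item On each side of the spine, one of the trees grafted on the middle
third is a barrier, its labels being taken relative to its root.
\item In each grafted tree, the labels differ from that of the root by
at most $K\xi$.
\end{itemize}

\begin{lemma}\label{lem:link}
For $\xi$ large, integers $a,b\in[\xi,2\xi]$ and
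$10A\xi^4\leq s\leq80A\xi^4$, there are at least $c\,12^s\xi^{-3}$
links with $s$ edges whose spine goes from the label $a$ to the label
$b$.
\end{lemma}
\begin{proof}
Fix $\sigma$. By the local limit theorem and the invariance principle
for random walk bridges, there are at least $c\,3^\sigma/\xi$ admissible
spines. There are at least $c\xi^4$ choices for the positions of two
barriers, and $c\xi^8$ choices for their sizes
$k_1,k_2\in[A\xi^4,2A\xi^4]$. By Lemma~\ref{lem:barrier},
\eqref{eq:forest} and the choice of $K$, there are at least
$c\,12^{k_i}\xi^{-6}$ admissible barriers of size $k_i$.

The other trees form a forest with $2\sigma-2$ trees and
$k=s-\sigma-k_1-k_2$ edges. Here $k$ is of order $\xi^4$ and $\sigma$ is
of order $\sqrt k$. By \eqref{eq:forest} there are at least
$c\,12^k4^\sigma\xi^{-4}$ admissible choices for this forest.

The product of all these numbers is $c\,12^s\xi^{-5}$. A link has at
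most $80$ grafted trees with $A\xi^4$ edges or more, so it is counted a
bounded number of times. It remains to sum over $\sigma$.
\end{proof}

\subsection{Fine schemes}

Fix a simplicial triangulation of $\Sg$, and give $\Sg$ the metric in
which its triangles are equilateral of side $1$. Subdivide each triangle
into $m^2$ triangles, and let $\sss_m$ be the dual map, rooted
arbitrarily. This is a cubic map whose faces have diameter at most
$C/m$. Its numbers $V,E,F$ of vertices, edges and faces are of order
$m^2$, and Euler's formula gives
\begin{equation}\label{eq:euler}
V+E=5F+10g-10 .
\end{equation}
Give each vertex of $\sss_m$ a label in $[\xi,2\xi]$, and replace each
edge by a link whose spine has the right labels at its ends. We call the
resulting labelled map a \emph{network}.

\begin{lemma}\label{lem:network}
For $m$ and $\xi$ large, the closure of a network has edge-width at
least $c\,m\xi$.
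\end{lemma}
\begin{proof}
We show that every path of at most $\varepsilon\xi$ chords lies in the
union of the three closed faces around some vertex of $\sss_m$.

If all its labels are negative, the path avoids the spines, so it stays
in one face. If all its labels exceed $2\xi$, then by (F1) none of its
chords passes over a corner of a vertex of $\sss_m$. Its vertices then
belong to a single link, and it stays in the two faces along that link.

In the remaining case all its labels lie in $[-\xi,3\xi]$. Choose one
barrier on each side of the middle third of each link. In each face,
these barriers cut the contour into arcs. Each arc passes by exactly one
vertex of $\sss_m$, which we call its \emph{zone}. The path avoids the
sources and the middle thirds of the spines. Hence, if one of its
vertices lies outside the chosen barriers, all the corners of that
vertex lie in arcs of the same zone.

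Each barrier contains a label at most $-4\xi$, so by (F1) no chord of
the path passes over a whole barrier. A chord of the path is therefore
either internal to a chosen barrier, or it touches or passes over
exactly one arc. In the second case we call it \emph{external} and give
it the zone of that arc. An external chord can be attached to a barrier
only at an exit of the barrier preceding its arc, or at an entrance of
the barrier following its arc.

Consider two external chords that are consecutive among the external
chords of the path. If they meet at a vertex outside the barriers, they
have the same zone. Otherwise they are joined inside one barrier by at
most $\varepsilon\xi$ internal chords, whose labels relative to the root
of the barrier lie in $[-7\xi,-2\xi]$. By the definition of a barrier,
they are both attached at entrances or both at exits, and again they
have the same zone. So all external chords have the same zone, and the
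path lies in the faces around it. If there is no external chord, the
path lies in one face.

A closed walk of length $L$ is a union of
$\lceil L/\lfloor\varepsilon\xi\rfloor\rceil$ such paths, each of
diameter at most $C/m$ in the fixed metric of $\Sg$. If
$L\leq c\,m\xi$ with $c$ small, the walk is contained in a disc.
\end{proof}

\begin{lemma}\label{lem:lower}
If $m$ and $n/m^2$ are large enough, then a proportion at least
$e^{-Cm^2}$ of the elements of $\Q_n$ have edge-width at least
$c\,m^{1/2}n^{1/4}$.
\end{lemma}
\begin{proof}
Take $\xi=\lfloor(n/(20AE))^{1/4}\rfloor$. Then $m\xi$ is of order
$m^{1/2}n^{1/4}$, and $n/E\in[20A\xi^4,40A\xi^4]$. There are at least
$\xi^{4(E-1)}$ ways of writing $n$ as a sum of $E$ sizes to which
Lemma~\ref{lem:link} applies. Indeed, start from sizes as equal as
possible and add $y_i-y_{i-1}$ to the $i$th one, where $y_0=y_E=0$ and
$0\leq y_i\leq\xi^4$. The number of networks with $n$ edges is therefore
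at least
\[
\xi^V\cdot\xi^{4(E-1)}\cdot c^E\,12^n\,\xi^{-3E}=c^E\,12^n\,\xi^{V+E-4}.
\]

The closure of a network can be rooted in $4n$ ways. Conversely, given
the rooted closure $\qq$, the network is determined by the labels and by
the position of the root of $\sss_m$, for which there are at most $2E$
choices. By \eqref{eq:delays}, the labels are determined by the set of
the $F$ sources and by their labels. For these there are at most
\[
\binom nF(C\xi)^F\leq(C\xi^5)^F
\]
choices. By \eqref{eq:euler}, the number of distinct rooted closures is
at least
\[
\frac{4n}{2E}\,c^E\,12^n\,\xi^{V+E-4-5F}\geq c^E\,12^n\,\xi^{10g-10}
\geq e^{-Cm^2}\,12^n\,n^{\frac52(g-1)} .
\]
We conclude with Lemma~\ref{lem:network} and \eqref{eq:count}.
\end{proof}

\subsection{Asymptotics}

\begin{theorem}\label{thm:count}
There are constants $c,C>0$, depending only on $g$, such that
\[
\exp(-C\ell^4/n)\;\leq\;\frac{|\Q_{n,\ell}|}{|\Q_n|}\;\leq\;C\exp(-c\,\ell^4/n).
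\]
The upper bound holds for all $n\geq2g$ and all $\ell$. The lower bound
holds for $n^{1/4}\leq\ell\leq c\sqrt n$.
\end{theorem}
\begin{proof}
For the lower bound, apply Lemma~\ref{lem:lower} with
$m=\lceil B\ell^2/\sqrt n\,\rceil$, where $B$ is a large constant. The
ratio $n/m^2$ is large if $\ell\leq c\sqrt n$ with $c$ small.

For the upper bound we may assume that $\Q_{n,\ell}$ is not empty, so
that $\ell\leq C\sqrt n$. Put $r=B\sqrt n/\ell$, which is at least $1$
for $B$ large. If $r\leq\ell/4$, then \eqref{eq:packlow} and
Lemma~\ref{lem:pack} bound the ratio by
$C\exp\big((CB^{-4}-cB^{-2})\,\ell^4/n\big)$, which suffices for $B$
large. If $r>\ell/4$, then $\ell^4/n\leq16B^2$ and there is nothing to
prove.
\end{proof}

\section{The scaling limit}

\subsection{Regular convergence}

A \emph{geodesic surface} is a geodesic metric space homeomorphic to
$\Sg$. Its \emph{systole} is the infimum of the lengths of its
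non-contractible loops. We turn a quadrangulation into a geodesic
surface by gluing into each face a round hemisphere whose equator has
length $4$. Every curve with its ends on the graph is then homotopic to
a curve in the graph that is no longer. So the distances between
vertices are unchanged, and the systole is the edge-width.

A sequence of geodesic surfaces $S_n$ converges \emph{regularly} to $X$
if it converges in the Gromov--Hausdorff sense and if, for every
$\epsilon>0$, there is $\delta>0$ such that for all large $n$ every loop
of diameter at most $\delta$ in $S_n$ is contractible in its
$\epsilon$-neighbourhood. In that case $X$ is a geodesic surface. This
is the theorem of Whyburn and Begle \cite{Beg}, in the form used for
random maps by Miermont \cite{Mi08} and Bettinelli \cite{Be12}.

\begin{lemma}\label{lem:regular}
If $S_n$ converges regularly to $X$, then the systole of $S_n$ converges
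to that of $X$. If moreover each point of $S_n$ lies on a
non-contractible loop of length at most $L+o(1)$, then each point of $X$
lies on a non-contractible loop of length at most $L$.
\end{lemma}
\begin{proof}
Embed all the spaces in one compact space, so that the convergence holds
for the Hausdorff distance. Let loops $\gamma_n$ of $S_n$ converge
uniformly to a loop $\gamma$ of $X$. For $n$ large, $\gamma_n$ is
contractible if and only if $\gamma$ is. To see this, triangulate finely
a contraction in one of the two spaces, move the vertices to nearby
points of the other space, and join them by geodesics. The resulting
triangles are small. They are contractible, by regularity in $S_n$, and
because $X$ is a compact surface.

Loops of bounded length in the $S_n$ have uniformly convergent
subsequences, and length is lower semicontinuous. Conversely, a loop of
length $L'$ in $X$ is a uniform limit of piecewise geodesic loops of
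length at most $L'+o(1)$ in $S_n$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $S$ be a geodesic surface of systole at least $1$, in which each
point lies on a non-contractible loop of length at most $1+\eta$. For
$r<1/2$, every loop in an open ball $B(x,r)$ is contractible in
$B(x,2r+\eta)$.
\end{lemma}
\begin{proof}
Every loop in $B(x,r)$ is contractible in $S$: joining its points to $x$
by geodesics decomposes it, up to homotopy, into loops of length less
than $1$. The given loop lies in a compact connected subsurface
$\Sigma\subset B(x,r)$, and each boundary curve of $\Sigma$ bounds a
disc in $S$. If all these discs were outside $\Sigma$, then
$\pi_1(\Sigma)$ would map onto $\pi_1(S)$, which is not trivial. So one
of them, say $D$, contains $\Sigma$.

Let $z$ be an interior point of $D$. A non-contractible loop through $z$
of length at most $1+\eta$ must leave $D$. Consider its arc through $z$
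that runs in $D$ between two points $u,v$ of $\partial D$, and let $a$
be the length of this arc. The arc is homotopic to an arc of
$\partial D$, and hence to the path formed by geodesics from $u$ to $x$
and from $x$ to $v$. Substituting this path gives $1<1+\eta-a+2r$. So
$d(z,x)<a/2+r<2r+\eta$, and $D\subset B(x,2r+\eta)$.
\end{proof}

\subsection{The main theorem}

Let $\mathcal H^2$ denote the two-dimensional Hausdorff measure. A
metric space is \emph{rectifiable} if it is covered, up to an
$\mathcal H^2$-null set, by countably many Lipschitz images of subsets
of $\mathbb R^2$.

\begin{theorem}\label{thm:main}
Let $g\geq1$, and let $(\ell_n)$ be a sequence such that
$\ell_n/n^{1/4}\to\infty$ and $\Q_{n,\ell_n}$ is not empty. Let $\qq_n$
be uniform in $\Q_{n,\ell_n}$. Then the vertex sets of the $\qq_n$, with
the distances $d/\ell_n$, form a tight sequence for the
Gromov--Hausdorff topology. Every subsequential limit $X$ almost surely
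has the following properties, where $c$ and $C$ depend only on $g$.
\begin{itemize}
\item[(i)] It is a geodesic space homeomorphic to $\Sg$, of diameter at
most $C$.
\item[(ii)] Its systole is $1$, and each of its points lies on a
non-contractible loop of length $1$.
\item[(iii)] For all $x\in X$ and $0<r\leq1/8$,
\[
c\,r^{-2}\leq P_r(X)\leq C\,r^{-2}
\qquad\text{and}\qquad
c\,r^2\leq\mathcal H^2(B(x,r))\leq\mathcal H^2(X)\leq C .
\]
In particular its Hausdorff dimension is $2$.
\item[(iv)] It is rectifiable, and each ball $B(x,r)$ with $r<1/2$ is
contractible in $B(x,2r)$.
\end{itemize}
\end{theorem}
\begin{proof}
Write $\ell=\ell_n$. Put $\xi=\max(1,\sqrt n/\ell)$ and
$h=(\ell n^{1/4})^{1/2}$. For $n$ large we have $\xi\leq h=o(\ell)$.
Call $\qq\in\Q_{n,\ell}$ \emph{good} if
\begin{equation}\label{eq:good}
\max_x\,\sys(x)\leq\ell+h
\qquad\text{and}\qquad
P_\xi(\qq)\leq B\,(\ell/\xi)^2,
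\end{equation}
where $B$ is a large constant.

The map $\qq_n$ is good with probability tending to $1$. For the first
condition this is Theorem~\ref{thm:slack}, since $h/n^{1/4}\to\infty$.
For the second, suppose first that $\ell\leq c\sqrt n$, with $c\leq1$ as
in Theorem~\ref{thm:count}. Then $n/\xi^4=(\ell/\xi)^2=\ell^4/n$. By
Lemma~\ref{lem:pack} and the lower bound of Theorem~\ref{thm:count}, the
condition fails with probability at most
$C\exp((C-cB)\,\ell^4/n)$, which tends to $0$ for $B$ large. If
$\ell>c\sqrt n$, then $\xi$ is bounded and the condition follows from
$P_\xi(\qq)\leq n$.

\emph{Tightness.} Let $\qq$ be good and $h\leq R\leq\ell/4$. Take
$P_{3R}(\qq)$ vertices at mutual distances greater than $3R$. The balls
of radius $R$ around them are at mutual distances greater than $\xi$.
By Lemma~\ref{lem:thick}, each of them contains $c(R/\xi)^2$ vertices
at mutual distances greater than $\xi$. Comparing with \eqref{eq:good},
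we get
\begin{equation}\label{eq:packup}
P_{3R}(\qq)\leq C\,(\ell/R)^2\qquad\text{for }h\leq R\leq\ell/4 .
\end{equation}
Since $\qq$ is connected, its diameter is then at most $C\ell$. By
Gromov's compactness criterion, the rescaled good maps of all sizes form
a relatively compact family. This proves tightness. It also shows that
every limit law is carried by the spaces $X$ that are limits of good
maps with $n\to\infty$. We fix such a deterministic convergent sequence.

\emph{Topology.} Let $S_n$ be the corresponding geodesic surfaces,
rescaled by $1/\ell$. They also converge to $X$. By \eqref{eq:good} they
satisfy the assumptions of Lemma~\ref{lem:fill} with some
$\eta_n\to0$. The convergence is therefore regular, which gives (i).
Lemma~\ref{lem:regular} then gives (ii).

Lemma~\ref{lem:fill} now applies to $X$ with $\eta=0$. For $r<1/2$ the
ball $B(x,r)$ is a connected non-compact surface, so it has the homotopy
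type of a graph. All its loops are contractible in $B(x,2r)$, and hence
so is the ball itself.

\emph{Area.} The bounds on $P_r(X)$ follow from \eqref{eq:packlow} and
\eqref{eq:packup}. The upper one implies $\mathcal H^2(X)\leq C$. By
(i) and the previous paragraph, there is a constant $\Lambda$, depending
only on $g$, such that each ball $B(x,r)$ with
$r<\operatorname{diam}(X)/\Lambda$ is contractible in $B(x,\Lambda r)$.
Basso, Marti and Wenger \cite[Corollary~1.2]{BMW} proved that a metric
space with this property, which is homeomorphic to a closed orientable
surface and has finite $\mathcal H^2$-measure, is rectifiable. They also
proved that it satisfies $\mathcal H^2(B(x,r))\geq c\,r^2$ for
$r\leq\operatorname{diam}(X)$, with $c$ depending only on $\Lambda$.
Since $\operatorname{diam}(X)\geq1/2$ by (ii), this completes (iii) and
(iv).
\end{proof}

By Kirchheim's theorem \cite{Ki}, rectifiability implies that $X$ is
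approximated by a normed plane at almost every point. In this sense the
limits are Finsler surfaces.

\subsection{The Brownian regime}

Let $\mathbf S_g$ be the limit in law of a uniform element of $\Q_n$
with its distances divided by $n^{1/4}$. Up to a scaling constant, this
is the Brownian surface of \cite{BM}.

\begin{corollary}\label{cor:brown}
For all $L\geq1$,
\[
e^{-CL^4}\leq\PP(\text{the systole of }\mathbf S_g\text{ is at least }L)\leq Ce^{-cL^4}.
\]
Let $\qq_n$ be uniform in $\Q_{n,\ell_n}$, with its distances divided by
$n^{1/4}$. If $\ell_n=o(n^{1/4})$, it converges in law to
$\mathbf S_g$. If $\ell_n=O(n^{1/4})$, it is tight, and every limit has
Hausdorff dimension $4$ almost surely.
\end{corollary}
\begin{proof}
Bettinelli \cite{Be12} showed that, along subsequences and for a
suitable coupling, the convergence of uniform elements of $\Q_n$ is
almost surely regular. (He fills the faces with boxes, which also
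preserves distances and edge-width.) By Lemma~\ref{lem:regular},
$\ew/n^{1/4}$ thus converges in law to the systole of $\mathbf S_g$,
which is positive. The tail bounds follow from
Theorem~\ref{thm:count}.

If $\ell_n=o(n^{1/4})$, we are conditioning on an event of probability
tending to $1$. If $\ell_n=O(n^{1/4})$, the probability of this event is
bounded below by Theorem~\ref{thm:count}. The sequence is then tight,
and the law of any limit is absolutely continuous with respect to that
of $\mathbf S_g$, which has dimension $4$ \cite{Be10}.
\end{proof}

\section{Conclusion}

The scaling limits of uniform quadrangulations of prescribed genus and
edge-width at least $\ell$ have dimension $4$ when $\ell=O(n^{1/4})$,
and dimension $2$ when $\ell\gg n^{1/4}$, up to the largest possible
value of $\ell$. Three questions are left open by our arguments.

The first is the uniqueness of the limit in Theorem~\ref{thm:main}. We
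conjecture that on the torus, for $n^{1/4}\ll\ell\ll n^{1/2}$, the limit
is the quotient of a normed plane by a lattice. The second is whether
the ratio of $\log(|\Q_n|/|\Q_{n,\ell}|)$ to $\ell^4/n$ converges in
this range. We expect its limit to be given by an isosystolic problem
for an area functional on Finsler metrics. The third concerns the
uniform measure on vertices, whose limits we expect to be equivalent to
$\mathcal H^2$.

\appendix
\section{Oscillations of the labels of a plane tree}

\subsection{The free label process}

Let $W$ be a simple random walk on $\{0,\ldots,k\}$, read as a piece of
the contour of a tree. An up-step traverses a new edge. A down-step
traverses again the last edge opened by an up-step and not yet closed,
or a new edge if there is none. Give the edges independent label
increments, uniform in $\{-1,0,1\}$, and let $Z_t$ be the label at time
$t$. We call $Z$ the \emph{free process}.

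Each half of the contour label process of a uniform labelled plane tree
with $k\geq2$ edges has, up to translation, a density at most $C$ with
respect to the free process. Indeed, by invariance under rerooting it is
enough to consider the $k$ middle steps of the contour. There are at
most $C2^aa^{-1/2}$ nonnegative paths of length $a$, and at most
$C2^a/a$ of them end at a given height. So at most $C2^kk^{-3/2}$ Dyck
paths of length $2k$ have given middle steps, out of a total of order
$4^kk^{-3/2}$.

Given $W$, the increment $Z_{t+h}-Z_t$ is a sum of
$D=W_t+W_{t+h}-2\min_{[t,t+h]}W$ independent label increments, and
$\PP(D\geq y)\leq Ce^{-cy^2/h}$. Hoeffding's inequality, with
$y=(r^2h)^{1/3}$, gives
\begin{equation}\label{eq:incr}
\PP(|Z_{t+h}-Z_t|\geq r)\leq Ce^{-cy^2/h}+2e^{-r^2/(2y)}
\leq C\exp\big(-c\,(r^4/h)^{1/3}\big).
\end{equation}

Let $s$ be a power of $2$. Call a dyadic subinterval of $[0,k]$ of
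length $s2^{-j}\geq1$, with $j\geq0$, \emph{bad} if the increment of $Z$
over it is at least $\frac12(1-2^{-1/8})\,2^{-j/8}\,r$ in absolute
value. By \eqref{eq:incr}, this has probability at most
\begin{equation}\label{eq:bad}
p_j=C\exp\big(-c\,2^{j/6}(r^4/s)^{1/3}\big).
\end{equation}
An integer interval of length less than $2s$ is a union of dyadic
intervals with disjoint interiors and lengths at most $s$, with at most
two of each length. So if the increment of $Z$ over it is at least $r$
in absolute value, it contains a bad interval.

\subsection{Proof of Lemma~\ref{lem:forest}}

We may assume $r^4\geq k$. Take $s\leq k<2s$. There are at most
$2^{j+1}$ dyadic intervals of length $s2^{-j}$. By \eqref{eq:bad}, the
range of the free process is therefore at least $r$ with probability at
most $\sum_j2^{j+1}p_j\leq C\exp(-c(r^4/k)^{1/3})$. Applying this with
$r/2$ to the two halves of the contour proves the lemma for one tree.

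In a uniform forest, given the sizes $k_i$ of the trees, each tree is
uniform. For $1\leq k_i\leq k\leq r^4$ we have
\[
\exp\big(-c\,(r^4/k_i)^{1/3}\big)\leq
C\,\frac{k_i}{k}\,\exp\big(-\tfrac c2\,(r^4/k)^{1/3}\big),
\]
and it remains to sum over $i$. \qed

\subsection{Proof of Lemma~\ref{lem:osc}}

Define $O_r(Z)$ for the free process as we did for trees. At most one of
the intervals counted by $O_r(T)$ straddles the middle of the contour.
So it is enough to prove that
$\EE\exp(c\,O_r(Z))\leq\exp(Ck/r^4)$.

Take $s\leq r^4<2s$, and let $B_j$ be the number of bad intervals of
length $s2^{-j}$. At most $k/s$ intervals with disjoint interiors have
length $s$ or more, so
\[
O_r(Z)\leq k/s+\sum_{j\geq0}B_j .
\]
Fix $j$ and $\theta>0$. For each dyadic interval $I$ of length
$s2^{-j}$, let $f_I$ be $e^\theta$ if $I$ is bad and $1$ otherwise. Each
edge is traversed at most twice. Hence, given $W$, each label increment
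affects at most two of the $f_I$, and Finner's inequality \cite{Fi}
gives
\[
\EE\big[e^{\theta B_j}\,\big|\,W\big]\leq\prod_I\EE\big[f_I^2\,\big|\,W\big]^{1/2}.
\]
The factor indexed by $I$ depends only on the steps of $W$ in $I$, so
these factors are independent. There are at most $2^jk/s$ of them, and
Jensen's inequality yields
\[
\EE\,e^{\theta B_j}\leq\exp\big(e^{2\theta}p_j\,2^jk/s\big).
\]
By \eqref{eq:bad}, this is at most $e^{Ck/s}$, uniformly in $j$, for
$\theta=\theta_j=c'2^{j/6}$ with $c'$ small. Finally we apply H\"older's
inequality with the weights $\omega_j=(1-2^{-1/6})2^{-j/6}$, whose sum
is $1$. The product $\omega_j\theta_j$ is a constant $c''>0$, and
\[
\EE\exp\Big(c''\sum_jB_j\Big)\leq\prod_j\big(\EE\,e^{\theta_jB_j}\big)^{\omega_j}\leq e^{Ck/s}.
\]
This gives the required bound. \qed

\end{document}
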